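\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{mydef}[prop]{Definition}
\newtheorem{corol}[prop]{Corollary}
\newtheorem{mythm}[prop]{Theorem}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand*\diff{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}

\title{The \L ojasiewicz-Simon gradient inequality\\ for one-dimensional integral varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the length functional on one-dimensional integral varifolds in a real analytic Riemannian manifold and show that it satisfies the \L ojasiewicz-Simon gradient inequality, with no restriction on multiplicities, junctions or topology. It follows that every one-dimensional integral Brakke flow in a compact region, with or without fixed end points, converges for large time to a single stationary geodesic net. The proof also bounds the number of edges of a stationary geodesic net in terms of its length.
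\end{abstract}

\section{Introduction}

The motion of networks of curves by curvature is the $L^2$-gradient flow of the length and a basic model for the evolution of grain boundaries. Classical solutions and their singularities are treated in \cite{MNPS}, the restarting of the flow from non-regular networks in \cite{INS}. Weak solutions that exist for all time were introduced by Brakke \cite{Brakke}; they have been constructed for very general initial data in \cite{KT} and, with fixed boundary, in \cite{ST}.

Much less is known about the behaviour of these solutions as $t\to\infty$. The dissipation of length yields a stationary limit along some sequence of times, but it leaves open whether this limit depends on the sequence; see the discussion of the long-time behaviour in \cite{MNPS} and \cite{ST}. The question is not a formal one, because stationary nets often come in continuous families. A hexagonal cell, for instance, can be inflated without changing the total length. Moreover, edges may collapse in the limit, different edges may merge into one of higher multiplicity, and the topology of a weak solution is not controlled at all. Our purpose is to prove that the limit is nevertheless unique.

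Let $(M,g)$ be a complete Riemannian manifold of dimension $n\ge2$, let $K\subset M$ be compact and let $P\subset K$ be a finite, possibly empty, set of fixed end points. The main examples are closed manifolds with $P=\emptyset$, and $M=\R^n$. A Brakke flow in $K$ with end points $P$ is a family $(\mu_t)_{t\geq0}$ of measures on $K$, almost all of which are one-dimensional integral varifolds with curvature vector $H_t\in L^2(\mu_t)$ away from $P$, such that
\begin{equation}\label{eq:brakke}
\mu_{t_2}(\varphi)-\mu_{t_1}(\varphi)\le\int_{t_1}^{t_2}\!\!\int\big(-\varphi|H_t|^2+\ip{\nabla\varphi,H_t}\big)\diff\mu_t\diff t
\end{equation}
for non-negative test functions $\varphi$ (see Definition~\ref{def:flow}). Classical network flows with fixed end points are of this type. The following statement is a well-known consequence of \eqref{eq:brakke} and Allard's compactness theorem.

\begin{mythm}[cf.\ \cite{Allard}, \cite{ST}]\label{thm:sub}
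For every Brakke flow in $K$ with end points $P$ there are times $t_i\to\infty$ such that $\mu_{t_i}$ converges on $M\setminus P$ to a stationary integral varifold.
\end{mythm}

We improve this to full convergence.

\begin{mythm}\label{thm:main}
Let $(M,g)$ be real analytic and let $(\mu_t)_{t\ge0}$ be a Brakke flow in $K$ with end points $P$. Then there is a finite sum $\mu_\infty$ of geodesic segments, stationary in $M\setminus P$, such that
\[
\mu_t(\varphi)\to\mu_\infty(\varphi)\quad\text{as }t\to\infty\quad\text{for all }\varphi\in C^0(M).
\]
\end{mythm}

The convergence takes place at least at a polynomial rate, see Remark~\ref{rem:rate}. To our knowledge the result is new even for $M=\R^2$ and for flat two-dimensional tori.

Our strategy is the one that Dall'Acqua, Pozzi and Spener \cite{DPS} apply to the elastic flow of open curves, and that goes back to Simon \cite{Simon}. One removes the invariance under reparametrizations, uses analyticity to obtain a gradient inequality, and deduces that the velocity is integrable in time and not merely square integrable. In \cite{DPS} the first step is achieved by writing nearby curves as normal graphs over the critical point. A varifold close to a stationary net need not be a graph over it in any sense, and it may have infinitely many junctions. Most of our work therefore goes into a substitute for the graph representation, Theorem~\ref{thm:dec}: an integral varifold with small total curvature $\eps$ is the sum of a \emph{bounded} number of arcs, each of which is straight up to an angle of order $\eps$. This leads to the \L ojasiewicz-Simon inequality of Theorem~\ref{thm:LS}.

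These two theorems are of interest for $\eps=0$ as well. By a \emph{vertex} of a finite sum of segments in $\R^n$ we mean a point of the support near which the support does not coincide with a straight line. The \emph{imbalance} at a point is the norm of the sum of the outgoing unit tangent vectors, counted with multiplicity.

\begin{corol}\label{cor:static}
\begin{enumerate}
\item[(i)] In a closed smooth Riemannian manifold $M$, every stationary one-dimensional integral varifold of length at most $\Lambda$ is a sum of at most $N(M,\Lambda)$ geodesic segments. If $M$ is analytic, these varifolds have only finitely many different lengths.
\item[(ii)] The number of vertices of a finite sum of segments in $\R^n$ is bounded in terms of $n$, the number of points with non-zero imbalance, and the sum of the imbalances.
\item[(iii)] The densities that occur at points of two-dimensional stationary integral varifolds in $\R^{n+1}$ form a closed discrete subset of $\R$.
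\end{enumerate}
\end{corol}

For $n=2$, statement (ii) is a conjecture attributed to Gromov in \cite{NP}.

Let us finally comment on related work. The closest result is due to Pluda and Pozzetta \cite{PP}. They prove a \L ojasiewicz-Simon inequality, and convergence of the flow, for planar networks with triple junctions that are $H^2$-close to a non-degenerate minimal network with the same underlying graph. They also give an example in which an edge collapses in infinite time, so that degenerate limits do occur. See \cite{PP2} for non-degenerate compact blow-ups, and \cite{HSS} for immortal curve shortening flow on analytic surfaces. The structure of an individual stationary one-dimensional varifold was determined by Allard and Almgren \cite{AA}, and the slicing identities in Section~\ref{sec:necks} are variants of theirs. The induction on clusters in Section~\ref{sec:bundles} is inspired by bounds on the number of collisions in particle systems \cite{Vas}, \cite{BFK}. The covering argument in Section~\ref{sec:cover} is a simple instance of the technique of \cite{CN}, \cite{NV}.

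In Section~\ref{sec2} we fix the notation and state the \L ojasiewicz-Simon inequality. We prove it in Section~\ref{sec3} for geodesic nets with a bounded number of edges and in Section~\ref{sec4} in general. Section~\ref{sec5} contains the proof of Theorem~\ref{thm:main}. The results that we quote, and two technical proofs, are placed in the Appendix.

\section{Notation}\label{sec2}

We write $\ip{\cdot,\cdot}$ and $\nabla$ for the metric and the connection of $M$, and $B_r(x)$ for open geodesic balls. Constants $C,c>0$ may change from line to line. A one-dimensional integral varifold is identified with its weight measure $\mu=\vartheta\,\mathcal H^1\llcorner\Sigma$, where $\Sigma$ is countably $1$-rectifiable and $\vartheta$ takes positive integer values. Its unit tangent $T$ is defined $\mu$-almost everywhere up to sign, and its length is $L(\mu):=\mu(M)$. The varifold of multiplicity one carried by an injective Lipschitz curve $c$ is denoted by $[c]$.

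\begin{mydef}\label{def:V}
Given $\Lambda>0$, let $\V=\V(K,P,\Lambda)$ be the set of one-dimensional integral varifolds $\mu$, including $\mu=0$, with $\spt\mu\subset K$ and $L(\mu)\le\Lambda$, for which there is a vector field $H\in L^1(\mu)$ such that
\begin{equation}\label{eq:fv}
\int\ip{\nabla_TX,T}\diff\mu=-\int\ip{H,X}\diff\mu
\end{equation}
for all smooth vector fields $X$ with compact support in $M\setminus P$. We set
\[
\eps(\mu):=\int|H|\diff\mu,\qquad \Sp:=\{L(\mu)\mid\mu\in\V,\ \eps(\mu)=0\},
\]
and call $\mu$ stationary if $\eps(\mu)=0$.
\end{mydef}

By Theorem~\ref{thm:quoted}(ii) we have $H\perp T$ $\mu$-almost everywhere.

\begin{mydef}\label{def:flow}
A Brakke flow in $K$ with end points $P$ is a family $(\mu_t)_{t\ge0}$ of finite Radon measures supported in $K$ with the following properties. For almost every $t$, $\mu_t$ is a one-dimensional integral varifold satisfying \eqref{eq:fv} with some $H_t\in L^2(\mu_t)$. The function $t\mapsto\int|H_t|^2\diff\mu_t$ is locally integrable. Inequality \eqref{eq:brakke} holds for all $0\le t_1<t_2$ and all $0\le\varphi\in C^1(M)$ that are constant near each point of $P$.
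\end{mydef}

Our gradient inequality reads as follows.

\begin{mythm}\label{thm:LS}
Let $(M,g)$ be real analytic. Then $\Sp$ is finite, and there are $C>0$ and $\theta\in(0,\frac12]$ such that
\begin{equation}\label{eq:LS}
\dist\big(L(\mu),\Sp\big)^{1-\theta}\le C\int|H|\diff\mu\qquad\text{for all }\mu\in\V.
\end{equation}
\end{mythm}

If $\mu$ is weakly close to a stationary $\bar\mu\in\V$, the left-hand side equals $|L(\mu)-L(\bar\mu)|^{1-\theta}$. Analyticity cannot be dropped: on a torus with metric $\diff x^2+h(x)^2\diff y^2$ the set $\Sp$ is infinite for large $\Lambda$ if the smooth function $h>0$ has infinitely many critical values.

Multiplying $g$ by a constant multiplies all lengths by a constant and does not change $\eps(\mu)$. In Sections~\ref{sec3} and \ref{sec4} we may and will therefore assume the following. Distinct points of $P$ have distance at least $50$. For every $x$ with $\dist(x,K)\le50$ the injectivity radius at $x$ exceeds $50$, and in normal coordinates on $B_{50}(x)$ the $C^3$-norm of $g_{ij}-\delta_{ij}$ is smaller than a suitable constant depending only on $n$.

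For such $x$ we write $r=r_x:=\dist(x,\cdot)$ and $\omega=\omega_x:=\exp_x^{-1}/r_x$. Given a unit vector $T$, we define $\beta\in[0,\pi]$ by $\cos\beta=\ip{T,\nabla r}$. On $\{0<r\le20\}$ we then have, with $C=C(n)$,
\begin{gather}
\frac{\sin^2\beta}{2r}\le\nabla^2r(T,T)\le\frac{2\sin^2\beta}{r},\qquad|\nabla_T\nabla r|\le\frac{2\sin\beta}{r},\label{eq:hess}\\
C^{-1}\sin\beta\le r\,|\diff\omega(T)|\le C\sin\beta,\qquad r^2|\nabla^2\omega(T,T)|\le C\sin\beta.\label{eq:omega}
\end{gather}
The last bound holds since $|\nabla^2\omega|\le Cr^{-2}$ and $\omega$ is constant along radial geodesics.

\section{Proof of the \L ojasiewicz-Simon inequality for geodesic nets}\label{sec3}

A \emph{geodesic net} $\Net$ consists of a finite graph, with multiple edges allowed and without isolated vertices, together with a point $x_v\in K$ for each vertex $v$, such that the two end points of each edge have distance in $(0,1]$. Each edge is realized by the shortest geodesic. Let $L(\Net)$ be the total length, let $b_v$ be the sum of the outgoing unit tangents of the edges at $v$, and set
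\[
b(\Net):=\sum_{v:\ x_v\notin P}|b_v|.
\]
In this section we show the following.

\begin{mythm}\label{thm:nets}
Let $(M,g)$ be real analytic and $N\in\mathbb N$. There are a finite set $\Sp_N\subset\R$ and constants $C>0$, $\theta\in(0,\frac12]$ such that every geodesic net with at most $N$ edges satisfies
\[
\dist\big(L(\Net),\Sp_N\big)^{1-\theta}\le C\,b(\Net).
\]
\end{mythm}

\begin{remark}
No positive lower bound on the lengths of the edges is assumed, and the length is not differentiable, let alone analytic, where an edge collapses. We restore analyticity by treating the directions of the edges as independent variables.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:nets}]
There are finitely many possibilities for the graph, for the set of vertices located in $P$, and for the positions of these vertices. We may thus fix these data. Call the remaining vertices free, and orient each edge $e$ from a vertex $e^-$ to a vertex $e^+$.

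Let $\mathcal X$ be the set of all $z=((x_v)_{v\text{ free}},(\xi_e)_e)$ such that $\dist(x_v,K)<1$, $\dist(x_{e^-},x_{e^+})<2$ and $\xi_e$ is a unit vector in $T_{x_{e^-}}M$. This is a real analytic manifold, which we equip with an arbitrary Riemannian metric. The function
\[
\mathcal A(z):=\sum_e\big\langle\xi_e,\exp_{x_{e^-}}^{-1}(x_{e^+})\big\rangle
\]
is analytic on $\mathcal X$. The conditions $x_v\in K$ and $\dist(x_{e^-},x_{e^+})\le1$ define a compact set $\mathcal Z\subset\mathcal X$. We cover the critical points of $\mathcal A$ in $\mathcal Z$ by finitely many of the open neighbourhoods given by Theorem~\ref{thm:quoted}(i). On the rest of $\mathcal Z$, $|\diff\mathcal A|$ has a positive lower bound. Hence there are a finite set $\Sp_N\ni0$ and constants $C$, $\theta\in(0,\frac12]$ with
\begin{equation}\label{eq:LojA}
\dist(\mathcal A(z),\Sp_N)^{1-\theta}\le C\,|\diff\mathcal A(z)|\qquad\text{for all }z\in\mathcal Z.
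\end{equation}

A net $\Net$ determines a point $z_\Net\in\mathcal Z$ if we let $\xi_e$ be the initial direction of the edge $e$. The function $\mathcal L(z):=\sum_e\dist(x_{e^-},x_{e^+})$ is smooth near $z_\Net$, and $\mathcal A\le\mathcal L$ with equality at $z_\Net$. Therefore $\mathcal A(z_\Net)=L(\Net)$ and $\diff\mathcal A(z_\Net)=\diff\mathcal L(z_\Net)$. Now $\mathcal L$ depends only on the points $x_v$, and its gradient with respect to $x_v$ is $-b_v$. Since the projections $z\mapsto x_v$ have bounded differentials on $\mathcal Z$, we get $|\diff\mathcal A(z_\Net)|\le Cb(\Net)$, and \eqref{eq:LojA} yields the claim.
\end{proof}

\section{Proof of the \L ojasiewicz-Simon inequality for all integral varifolds}\label{sec4}

We now reduce Theorem~\ref{thm:LS} to Theorem~\ref{thm:nets}. The reduction works for any smooth metric.

\begin{mydef}
An arc is an injective Lipschitz curve $c:[0,\ell]\to M$ with $0<\ell\le1$, parametrized by arc-length. It is $\eta$-straight if there is a parallel unit vector field $E$ along $c$ such that $|c'-E|\le\eta$ almost everywhere.
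\end{mydef}

Subarcs and reversals of $\eta$-straight arcs are $\eta$-straight, and $0$-straight arcs are geodesics.

\begin{mythm}\label{thm:dec}
There are $\eps_0>0$ and $N\in\mathbb N$, depending only on $(M,g)$, $K$, $P$ and $\Lambda$, such that every $\mu\in\V$ with $\eps(\mu)\le\eps_0$ can be written as $\mu=[c_1]+\dots+[c_k]$ with $k\le N$ arcs $c_i$ that are $N\eps(\mu)$-straight.
\end{mythm}

The arcs may intersect and overlap in an arbitrary way. We will compare them with their chords by means of the next lemma, which is proved in Appendix~\ref{app:tech}.

\begin{lemma}\label{lem:chord}
There are $\eta_0,C>0$, depending only on $n$, with the following property. Let $c:[0,\ell]\to M$ be an $\eta$-straight arc with $\eta\le\eta_0$, and let $x:=c(0)$ satisfy $\dist(x,K)\le2$. Let $\xi$ be the initial direction of the shortest geodesic from $x$ to $c(\ell)$. Then, in normal coordinates at $x$,
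\[
|c'-\xi|+|c'-\nabla r_x|\le C\eta\quad\text{a.e.},\qquad 0\le\ell-\dist(c(0),c(\ell))\le C\eta^2.
\]
\end{lemma}

\subsection{Bundles}\label{sec:bundles}

We begin with varifolds that are already given as sums of curves with a common parameter.

\begin{mydef}\label{def:bal}
Let $I$ be an open interval and $\eps\ge0$. Lipschitz curves $c_1,\dots,c_m:I\to M$ with $\frac12\le|c_i'|\le2$ and unit tangents $T_i$ form an $\eps$-balanced family if there are vector fields $H_i\perp T_i$ along $c_i$ such that $h:=\sum_i|H_i||c_i'|$ satisfies $\int_Ih\diff t\le\eps$ and
\begin{equation}\label{eq:bal}
\frac{\diff}{\diff t}\sum_i\ip{T_i,X}=\sum_i\big(\ip{\nabla_{T_i}X,T_i}+\ip{H_i,X}\big)|c_i'|
\end{equation}
in the sense of distributions on $I$, for every smooth vector field $X$.
\end{mydef}

It suffices that $X$ be smooth near the curves. We call $t\in I$ \emph{regular} if it is a Lebesgue point of all $c_i'$. At regular times $\sum_i\ip{T_i,X}$ agrees with its locally absolutely continuous representative. We say that the family \emph{splits} on an open subinterval if the indices can be divided into two non-empty groups such that $c_i(t)\ne c_j(t)$ throughout this subinterval whenever $i$ and $j$ belong to different groups. Cutting off $X$, locally in $t$, one sees that each group is then $\eps$-balanced there.

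For a point $x$ not lying on the curves we put
\[
G_x(t):=\sum_i(1-\cos\beta_i)=\frac12\sum_i|T_i-\nabla r_x|^2,\qquad u_x:=\sqrt{G_x}.
\]
Since $H_i\perp T_i$, we have $|\ip{H_i,\nabla r_x}|\le|H_i|\sin\beta_i\le\sqrt2\,|H_i|\,u_x$. So \eqref{eq:bal} with $X=\nabla r_x$ gives
\begin{equation}\label{eq:G}
\Big|G_x'+\sum_i\nabla^2r_x(T_i,T_i)|c_i'|\Big|\le\sqrt2\,u_xh.
\end{equation}

\begin{lemma}\label{lem:radial}
Consider an $\eps$-balanced family on $I=(a,b)\subset(0,1)$ and a point $x$ with $\dist(x,K)\le2$. Suppose that $t/2\le r_x(c_i(t))\le2t$ and $\cos\beta_i\ge0$ for all $i$ and almost all $t$. Then for $a<s<t<b$
\[
u_x(t)\le\Big(\frac st\Big)^{1/16}u_x(s)+\eps,\qquad\int_s^bu_x(\tau)\frac{\diff\tau}{\tau}\le16\,(u_x(s)+\eps).
\]
\end{lemma}

\begin{proof}
As $\sin^2\beta_i\ge1-\cos\beta_i$, it follows from \eqref{eq:hess} and \eqref{eq:G} that $G_x'\le-G_x/(8t)+\sqrt2\,u_xh$. For $\kappa>0$ the function $\tilde u:=\sqrt{G_x+\kappa^2}-\kappa\geq0$ thus satisfies $\tilde u'\le-\tilde u/(16t)+h$. Integrate this inequality with and without the factor $t^{1/16}$, and let $\kappa\searrow0$.
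\end{proof}

An $\eps$-balanced family is called a \emph{$\delta_1$-bundle} if, in some normal coordinates centred at a point of $K$, it lies in the unit ball and has the form
\[
c_i(t)=(t,y_i(t))\in\R\times\R^{n-1},\qquad|y_i'|\le\delta_1,\qquad|I|\le\delta_1.
\]

\begin{prop}\label{prop:bundle}
For every $m$ there are $\delta_1>0$ and $N_m\in\mathbb N$, depending only on $n$ and $m$, such that the following holds for all $\eps\ge0$. In an $\eps$-balanced $\delta_1$-bundle of at most $m$ curves, each curve is a concatenation of at most $N_m$ arcs that are $N_m\eps$-straight.
\end{prop}

\begin{proof}
We argue by induction on $m$. The constants $C,c,c_1$ below depend only on $n$ and $m$; two large integers $A,R$ and the number $\delta_1$ will be chosen in terms of them. Vectors at different points are compared in the coordinates of the bundle. Set
\[
D(t):=\max_{i,j}|y_i(t)-y_j(t)|,\qquad v(t):=\max_{i,j}|y_i'(t)-y_j'(t)|,\qquad\sigma(t):=D(t)+v(t).
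\]

\emph{Step 1: the size of $\sigma(t)$ is conserved.} Fix a regular time $s$. Let $x$ be the point at distance $10$ behind $c_1(s)$ on the geodesic tangent to $c_1$ at $s$, and let $X:=\nabla r_x$. On the unit ball $X$ is $C$-Lipschitz and its first component satisfies $X^1\ge\frac12$. As $T_1(s)=X(c_1(s))$, we have $u_x(s)\le C\sigma(s)$. By \eqref{eq:hess} and \eqref{eq:G}, $|G_x'|\le CG_x+\sqrt2\,u_xh$. Gronwall's lemma, applied to $\sqrt{G_x+\kappa^2}$ with $\kappa\searrow0$, yields
\[
u_x\le C(\sigma(s)+\eps)\quad\text{on }I.
\]
Because $|T_i-X|+|\nabla_{T_i}X|\le Cu_x$, comparison of $X$ with a parallel field shows that
\begin{equation}\label{eq:straight}
\text{each }c_i\text{ is }C(\sigma(s)+\eps)\text{-straight.}
\end{equation}
Moreover $|y_i'-w(c_i)|\le Cu_x$ for the $C$-Lipschitz map $w:=(X^2,\dots,X^n)/X^1$. Gronwall's lemma for $y_i-y_j$ now gives
\begin{equation}\label{eq:sigma}
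\sigma(t)\le C(\sigma(s)+\eps)\qquad\text{for all regular }s,t.
\end{equation}

Let $\sigma$ be the supremum of $\sigma(t)$ over the regular times. If $\sigma\le A\eps$, the claim follows from \eqref{eq:straight}. This covers the case $m=1$. So assume $\sigma>A\eps$. For $A$ large, \eqref{eq:sigma} implies
\begin{equation}\label{eq:lower}
\sigma(t)\ge c\sigma\qquad\text{for all regular }t.
\end{equation}
By the induction hypothesis it is enough to divide $I$ into a bounded number of intervals on each of which the bundle splits.

Let $d$ be the minimum of $D$ on $\bar I$, attained at $t_0$. Reflecting the first coordinate if necessary, we need only treat the part of $I$ to the right of $t_0$. We shift the parameter so that this part becomes $(0,t_1)$, and set $t_*:=Rd/\sigma$. Note that
\begin{equation}\label{eq:D}
d\le D(t)\le d+\sigma t.
\end{equation}
We will use twice that $m$ points forming a set of diameter $D>0$ can be divided into two non-empty groups at distance at least $D/m$ from each other.

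\emph{Step 2: times before $t_*$.} If $d=0$ there are none. Otherwise, at any time the curves form two groups at distance at least $d/m$. Relative velocities are at most $\sigma$, so these groups remain disjoint during the following open interval of length $d/(m\sigma)$. Hence $(0,\min\{t_*,t_1\})$ can be divided into at most $mR$ intervals on which the bundle splits.

\emph{Step 3: times after $t_*$.} Suppose $t_*<t_1$. We show that the bundle splits on the whole of $(t_*,t_1)$. Since $t_1\le\delta_1$, \eqref{eq:D} gives $D\le2\delta_1\sigma$ on $(0,t_1)$. For small $\delta_1$ we infer from \eqref{eq:lower} that
\begin{equation}\label{eq:v}
v(t)\ge c\sigma/2\qquad\text{for all regular }t\in(0,t_1).
\end{equation}
In particular $\sigma\le C\delta_1$.

Now let $x:=c_1(0)$ and $t>d/\sigma$. Then $D(t)\le2\sigma t$, and $t/2\le r_x\le2t$ on the convex hull of the points $c_i(t)$. On this set $\nabla r_x$ is $(C/t)$-Lipschitz. By \eqref{eq:straight} and Lemma~\ref{lem:chord} we have $|T_1-\nabla r_x|\le C\sigma$. Hence
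\[
|T_i-\nabla r_x|\le C\sigma+CD(t)/t\le C\sigma\qquad\text{for all $i$ and a.e. }t\in(d/\sigma,t_1).
\]
Thus Lemma~\ref{lem:radial} applies on $(d/\sigma,t_1)$, and $u_x\le C\sigma$ there. Put $\gamma:=R^{-1/16}+A^{-1}$. The first estimate of the lemma with $s=t/R$, followed by the second, gives
\[
u_x\le C\gamma\sigma\quad\text{on }(t_*,t_1),\qquad\int_{t_*}^{t_1}u_x\frac{\diff t}{t}\le C\gamma\sigma.
\]
By \eqref{eq:omega}, each direction $\omega_i:=\omega_x\circ c_i$ has total variation at most $C\gamma\sigma$ on $(t_*,t_1)$.

The vector $\nabla r_x$ at $\exp_x(r\omega)$ is the velocity at time $r$ of the geodesic with initial direction $\omega$, so it is a $C$-Lipschitz function of $(r,\omega)$. At a regular time $t\in(t_*,t_1)$ we therefore obtain from \eqref{eq:v}
\[
\frac{c\sigma}2\le C\max_{i,j}|T_i-T_j|\le C\gamma\sigma+C\delta_1\sigma+C\max_{i,j}|\omega_i(t)-\omega_j(t)|.
\]
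For $\gamma$ and $\delta_1$ small, the directions $\omega_i(t)$ thus form a set of diameter at least $c_1\sigma$. Divide them into two groups at distance at least $c_1\sigma/m$. If $A$ and $R$ are so large that $C\gamma<c_1/(2m)$, the two groups stay apart on all of $(t_*,t_1)$. This completes the induction.
\end{proof}

\subsection{Necks}\label{sec:necks}

From now on let $\mu\in\V$ with $\eps:=\eps(\mu)\le1$. For $x\in K$ put $\varrho(x):=\min\{1,\dist(x,P\setminus\{x\})\}$, and define for almost every $s\in(0,\varrho(x))$ the flux
\[
f_x(s):=\sum_{\Sigma\cap\{r_x=s\}}\vartheta\,|\cos\beta|.
\]
By the coarea formula, $\int\psi(r)\cos^2\beta\diff\mu=\int\psi f_x\diff s$. Inserting $X=\psi(r)\nabla r$ into \eqref{eq:fv}, we see that $f_x$ has a right-continuous representative with
\begin{equation}\label{eq:flux}
f_x(b)-f_x(a)=\int_{\{a<r\le b\}}\big(\nabla^2r(T,T)+\ip{H,\nabla r}\big)\diff\mu
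\end{equation}
for $0<a<b<\varrho(x)$. In view of \eqref{eq:hess} this yields
\begin{equation}\label{eq:mono}
0\le\int_{\{a<r\le b\}}\frac{\sin^2\beta}{r}\diff\mu\le2\big(f_x(b)-f_x(a)+\eps\big).
\end{equation}

\begin{lemma}\label{lem:Q}
There is an integer $Q=Q(\Lambda)\ge1$ such that
\begin{equation}\label{eq:Q}
f_x(s)\le Q,\qquad\mu(B_s(x))\le10Qs\qquad\text{for all }x\in K,\ 0<s\le\varrho(x)/2.
\end{equation}
\end{lemma}

\begin{proof}
For a fixed centre, the first bound implies the second. Indeed, writing $1=\cos^2\beta+\sin^2\beta$ and using \eqref{eq:mono}, we get $\mu(\{s/2<r\le s\})\le Qs/2+2(Q+1)s\le5Qs$, and we sum over dyadic scales.

By \eqref{eq:mono}, $f_x(s)\le f_x(b)+1$ for $b>s$. Averaging over $b\in(\varrho/2,\varrho)$, where $\varrho=\varrho(x)$, gives $f_x(s)\le1+2\mu(B_\varrho(x))/\varrho$. If $\varrho=1$, this is at most $Q_0:=1+2\Lambda$. This applies to every $p\in P$, and hence $\mu(B_s(p))\le10Q_0s$ for all $s>0$. If $\varrho<1$, then $B_\varrho(x)\subset B_{2\varrho}(p)$ for some $p\in P$, and so $f_x(s)\le1+40Q_0$.
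\end{proof}

\begin{mydef}
A $\delta$-neck is a triple $(x,a,b)$ with $x\in K$ and $0\le a<b\le\min\{\delta,\varrho(x)/2\}$ such that the oscillation of $f_x$ on $(a,b)$ is at most $\delta$. Its centre is $x$ and its core is the set $\{8a<r_x<b/8\}$.
\end{mydef}

It is essential below that no upper bound on $b/a$ is required.

\begin{prop}\label{prop:neck}
There are $\delta\in(0,\frac12)$ and $C$, depending only on $n$ and $Q$, with the following property. If $\eps\le\delta$ and $(x,a,b)$ is a $\delta$-neck with $16a<b$, then on $\{4a<r_x<b/4\}$ the varifold $\mu$ is the sum of at most $Q$ Lipschitz curves parametrized by $r_x\in(4a,b/4)$. Each of them is a concatenation of at most $C$ arcs that are $C\eps$-straight.
\end{prop}

\begin{proof}
\emph{Step 1: the tangents are almost radial.} We claim that
\begin{equation}\label{eq:slope}
\sin\beta\le C\delta^{1/2}\qquad\mu\text{-a.e. in }U:=\{2a<r<b/2\}.
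\end{equation}
Fix $s\in(2a,b/2)$. By \eqref{eq:mono}, \eqref{eq:Q} and the Cauchy-Schwarz inequality,
\[
\int_{\{s/2<r<2s\}}\sin\beta\diff\mu\le C\delta^{1/2}s.
\]
Choose $\zeta\in C_c^\infty((s/2,2s),[0,1])$ with $\zeta=1$ near $s$ and $|\zeta'|\le C/s$. Let $w$ be one of the $n$ components of $\omega$. Given $0\le\psi\in C_c^\infty(\R)$, let $\Psi$ be its primitive with $0\le\Psi\le\|\psi\|_{L^1}$. For $X=s\,\zeta(r)\Psi(w)\nabla w$ we have
\[
\ip{\nabla_TX,T}=s\zeta\psi(w)\,\diff w(T)^2+s\Psi(w)\big(\zeta'\cos\beta\,\diff w(T)+\zeta\nabla^2w(T,T)\big).
\]
By \eqref{eq:omega} the last summand is bounded by $C\|\psi\|_{L^1}s^{-1}\sin\beta$, and $|X|\le C\|\psi\|_{L^1}$. Hence \eqref{eq:fv} and the coarea formula give
\[
\int_\R\psi(\tau)\sum_{\Sigma\cap\{w=\tau\}}\vartheta\,\zeta\,s|\diff w(T)|\diff\tau\le C\delta^{1/2}\|\psi\|_{L^1}.
\]
So the sum is at most $C\delta^{1/2}$ for almost every $\tau$. Since $\vartheta\ge1$, the subset of $\Sigma$ on which $\zeta=1$ and $s|\diff w(T)|>C\delta^{1/2}$ misses almost every level set of $w$. By the coarea formula it is a $\mu$-null set. Using this for all components $w$, and recalling \eqref{eq:omega}, we obtain \eqref{eq:slope}.

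\emph{Step 2: decomposition into curves.} By Lemma~\ref{lem:select} in the Appendix, for small $\delta$ we have $\mu\llcorner U=[c_1]+\dots+[c_m]$ with $m\le Q$, where
\[
c_i(r)=\exp_x(r\omega_i(r)),\qquad r|\omega_i'(r)|\le C\delta^{1/2},\qquad r\in(2a,b/2).
\]
Testing \eqref{eq:fv} with $\psi(r)X$ shows that these curves form an $\eps$-balanced family, with $H_i=H\circ c_i$. We have $u_x\le C\delta^{1/2}$. By Lemma~\ref{lem:radial} and \eqref{eq:omega}, the total variation of each $\omega_i$ on the entire interval $(2a,b/2)$ is at most $C\delta^{1/2}$.

\emph{Step 3: reduction to bundles.} Consider the equivalence relation on the indices generated by ``$c_i$ meets $c_j$''. The curves are relatively closed in $U$, so the sum over each class satisfies \eqref{eq:fv} in $U$ by itself. Within one class, all values $\omega_i(r)$ lie within $C\delta^{1/2}$ of a single unit vector, which we may take to be $e_1$. In normal coordinates at $x$ we then have $|c_i'-e_1|\le C\delta^{1/2}$. Hence the curves of the class are graphs over the first coordinate $t$, with slope at most $C\delta^{1/2}$, and $r/2\le t\le r$ along them.

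These graphs are defined at least for $t\in(2a,b/4)$. Testing \eqref{eq:fv} with $\psi(t)X$, cut off away from the curves, we see that they are $\eps$-balanced in this parametrization as well. For small $\delta$ they form a $\delta_1$-bundle as required in Proposition~\ref{prop:bundle} for $Q$ curves. Since this bundle contains all points of the class with $4a<r<b/4$, the claim follows.
\end{proof}

\subsection{Covering by necks}\label{sec:cover}

We fix $\delta$ as in Proposition~\ref{prop:neck} and assume $\eps\le\eps_0:=\delta/6$. Choose $0\le\chi\in C_c^\infty((1,2))$ with integral one, and put for $y\in K$ and $0<s\le\varrho(y)/4$
\[
\Theta(y,s):=\int\chi(\tau)f_y(s\tau)\diff\tau=\frac1s\int\chi(r_y/s)\ip{T,\nabla r_y}^2\diff\mu.
\]
The second expression is continuous in $y$. By \eqref{eq:mono} and \eqref{eq:Q} we have $0\le\Theta\le Q$ and, for $0<t\le s$,
\begin{equation}\label{eq:Theta}
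\Theta(y,t)\le\Theta(y,s)+\eps,\qquad f_y(t)-\eps\le\Theta(y,s)\le f_y(2s)+\eps.
\end{equation}

\begin{lemma}\label{lem:cover}
Let $Z\subset K$ be compact and let $s>0$ satisfy $\diam Z\le s/10$ and $4s\le\min\{\delta,\varrho(y)\}$ for all $y\in Z$. Then $Z$ is covered by the cores and centres of at most $C(n,Q)$ $\delta$-necks.
\end{lemma}

\begin{proof}
We show by induction on $k\ge0$ that a number $C_k(n)$ of necks suffices if, in addition, $\Theta(\cdot,s)<k\delta/2$ on $Z$. Any $k>2Q/\delta$ then gives the lemma. For $k=0$ the set $Z$ is empty. Let $k\ge1$, $q:=(k-1)\delta/2$ and
\[
\lambda:=\inf\{t\in(0,s]\mid\Theta(y,t)\ge q\text{ for some }y\in Z\},
\]
with $\lambda:=s$ if there is no such $t$. If $\lambda>0$, the induction hypothesis applies, at the scale $\lambda/2$, to every compact subset of $Z$ of diameter at most $\lambda/20$. If $\lambda\ge s/2$, then $Z$ is a union of $C(n)$ such subsets and we are done.

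Suppose $\lambda<s/2$. Choose $t_j\to\lambda$ and $y_j\to y$ in $Z$ with $\Theta(y_j,t_j)\ge q$. By \eqref{eq:Theta} and continuity, $\Theta(y,t)\ge q-\eps$ for $t\in(\lambda,s]$. Using \eqref{eq:Theta} once more, we find
\[
q-2\eps\le f_y(t)\le q+\delta/2+\eps\qquad\text{for }t\in(2\lambda,s).
\]
Thus $(y,2\lambda,s)$ is a $\delta$-neck. Its core contains all of $Z$ except $Z\cap\{r_y\le16\lambda\}$. If $\lambda=0$, this set is the centre. If $\lambda>0$, it is a union of $C(n)$ compact sets of diameter at most $\lambda/20$, to which we apply the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Here $C$ may depend on $(M,g)$, $K$, $P$ and $\Lambda$. We first show that $K$ is covered by the cores and centres of at most $C$ $\delta$-necks. For $K\cap\{\dist(\cdot,P)\ge\delta\}$ this follows from Lemma~\ref{lem:cover} with $s=\delta/4$.

Let $p\in P$. By \eqref{eq:flux} and \eqref{eq:Q}, on $(0,\delta)$ the flux $f_p$ is the sum of a function of variation at most $\eps$ and a non-decreasing function of oscillation at most $Q+1$. Hence there are $0=t_0<t_1<\dots<t_J=\delta$ with $J\le C$ such that each $(p,t_{j-1},t_j)$ is a $\delta$-neck. A point of $K\cap B_\delta(p)\setminus\{p\}$ outside the cores of these necks lies in one of the shells $K\cap\{t_j/8\le r_p\le8t_j\}$, $j\ge1$. On such a shell $\varrho\ge t_j/8$, so it is a union of $C(n)$ sets to which Lemma~\ref{lem:cover} applies with $s=t_j/32$. This gives the covering.

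Let $A_1,A_2,\dots$ be the non-empty cores in this covering. By Proposition~\ref{prop:neck} the set $F:=\spt\mu\cap\bigcup_j\partial A_j$ has at most $C$ points. The same proposition represents $\mu$, on an open set containing $A_j$, as a sum of at most $C$ arcs that are $C\eps$-straight. Cut all these arcs at the points of $F$. The arcs are injective and lie in $\spt\mu$. So we obtain at most $C$ subarcs, and the interior of each is either contained in or disjoint from any given $A_i$. From the $j$-th representation we keep the subarcs whose interior lies in $A_j\setminus\bigcup_{i<j}A_i$. The sum of all arcs kept is the restriction of $\mu$ to $\bigcup_jA_j$. This equals $\mu$, since the centres form a null set.
\end{proof}

Before we conclude, we record a compactness property.

\begin{lemma}\label{lem:compact}
If $\mu_k\in\V$ and $\eps(\mu_k)\to0$, then a subsequence converges weakly to a stationary $\mu\in\V$, and $L(\mu_k)\to L(\mu)$ along this subsequence.
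\end{lemma}

\begin{proof}
Since $K$ is compact, a subsequence converges weakly to a measure $\mu$ on $K$, with convergence of the total mass. By Theorem~\ref{thm:quoted}(iii), $\mu$ is a stationary integral varifold in $M\setminus P$. By \eqref{eq:Q}, $\mu(P)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LS}]
Let $\mu\in\V$ with $\eps=\eps(\mu)$ small, and decompose $\mu$ as in Theorem~\ref{thm:dec}. Cut each arc at those end points of the other arcs that lie in its interior. This produces at most $N':=N(2N+1)$ arcs, and no end point lies in the interior of an arc. Replacing each arc by its chord, we obtain a geodesic net $\Net$ whose vertices are the end points. By Lemma~\ref{lem:chord},
\begin{equation}\label{eq:length}
|L(\mu)-L(\Net)|\le C\eps^2.
\end{equation}

Let $x=x_v\notin P$ be a vertex. Near $x$ the varifold $\mu$ consists of the arcs with end point $x$, which we orient away from $x$. In normal coordinates at $x$ let $X_\rho:=\psi(r_x/\rho)\,e$. Here $e$ is a constant unit vector, and $\psi$ is smooth and non-increasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. By Lemma~\ref{lem:chord}, $r_x$ increases at a rate of at least $\frac12$ along each of these arcs $c$. If $\xi$ is the initial direction of the chord of $c$, we get for small $\rho$
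\[
\int_c\ip{\nabla_TX_\rho,T}\diff s=\int_c\ip{e,T}\frac{\diff}{\diff s}\psi(r_x/\rho)\diff s+O(\rho)=-\ip{e,\xi}+O(\eps+\rho).
\]
On the other hand $\int\ip{H,X_\rho}\diff\mu\to0$ as $\rho\to0$. Hence \eqref{eq:fv} gives $|b_v|\le C\eps$, so that $b(\Net)\le C\eps$. Theorem~\ref{thm:nets} and \eqref{eq:length} now imply, since $\theta\le\frac12$,
\begin{equation}\label{eq:almost}
\dist(L(\mu),\Sp_{N'})\le C\eps^{1/(1-\theta)}+C\eps^2\le C\eps^{1/(1-\theta)}.
\end{equation}

Taking $\eps=0$ we see that $\Sp\subset\Sp_{N'}$, so $\Sp$ is finite. By Lemma~\ref{lem:compact} there is $\eps_1>0$ such that, for $\eps(\mu)\le\eps_1$, the point of $\Sp_{N'}$ nearest to $L(\mu)$ belongs to $\Sp$. Decreasing $\eps_1$ if necessary, we obtain \eqref{eq:LS} for such $\mu$ from \eqref{eq:almost}. For $\eps(\mu)>\eps_1$ it holds with a larger constant, because $0\in\Sp$ and $L(\mu)\le\Lambda$.
\end{proof}

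\begin{proof}[Proof of Corollary~\ref{cor:static}]
(i) This is the case $\eps=0$, $K=M$, $P=\emptyset$ of Theorems~\ref{thm:dec} and \ref{thm:LS}.

(ii) Suppose that $k$ points have non-zero imbalance and that the imbalances add up to $B$. A vector of norm $a>0$ in $\R^n$ is a sum of $\lceil a\rceil+1$ unit vectors. Hence we can attach at most $Q:=\lceil B\rceil+2k$ rays at these points so as to obtain a stationary integral varifold $\mu$ in $\R^n$. By \eqref{eq:flux} each $f_y$ is non-decreasing, and its limit at infinity is the number of rays. So \eqref{eq:Q} holds for all centres and radii.

The proofs of Proposition~\ref{prop:neck} and Lemma~\ref{lem:cover} are local and use only \eqref{eq:fv} and \eqref{eq:Q}. They therefore apply to $\mu$, with $P=\emptyset$ and $\eps=0$. After a dilation the original segments lie in the interior of a closed ball $Z$ of diameter $\delta/40$. It follows that $\spt\mu\cap Z$ is a union of at most $C(n,Q)$ segments and points. A vertex of $\mu$ in the interior of $Z$ is one of these points, an end point of a segment, or the intersection of two non-parallel segments. Thus there are at most $C(n,Q)$ of them. Apart from the $k$ given points, every vertex of the original sum is a vertex of $\mu$.

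(iii) The density at a point equals the density at the vertex of a tangent cone. Such a cone is stationary and integral \cite{Allard}. Its link is a stationary one-dimensional integral varifold in the round sphere $\mathbb S^n$, whose length is $2\pi$ times the density. Now apply (i).
\end{proof}

\section{Main result: convergence to a stationary net}\label{sec5}

We return to the evolution problem. Since \eqref{eq:LS} holds on the whole of $\V$, we do not have to show that the flow stays in a neighbourhood of a particular critical point.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L(t):=\mu_t(M)$, $\Lambda:=L(0)+1$ and $w(t):=\|H_t\|_{L^2(\mu_t)}$. With $\varphi\equiv1$, \eqref{eq:brakke} shows that $L$ is non-increasing and that, with $L_\infty:=\lim_{t\to\infty}L(t)$,
\begin{equation}\label{eq:diss}
\mathcal D(t):=\int_t^\infty w^2\diff\tau\le L(t)-L_\infty.
\end{equation}
For almost every $t$ we have $\mu_t\in\V$ and $\eps(\mu_t)\le\Lambda^{1/2}w(t)$. By \eqref{eq:diss} and Lemma~\ref{lem:compact} there are $t_i\to\infty$ such that $\mu_{t_i}$ converges weakly to a stationary $\mu_\infty\in\V$, and $L_\infty=L(\mu_\infty)\in\Sp$. By Theorem~\ref{thm:dec}, $\mu_\infty$ is a finite sum of geodesic segments.

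As $\Sp$ is finite, there is $\bar t$ such that $\dist(L(t),\Sp)=L(t)-L_\infty$ for $t\ge\bar t$. Theorem~\ref{thm:LS} and \eqref{eq:diss} give
\begin{equation}\label{eq:LSflow}
\mathcal D(t)^{1-\theta}\le(L(t)-L_\infty)^{1-\theta}\le Cw(t)\qquad\text{for a.e. }t\ge\bar t.
\end{equation}
As long as $\mathcal D>0$, it follows that
\[
-\frac{\diff}{\diff t}\mathcal D^\theta=\theta\,\mathcal D^{\theta-1}w^2\ge\frac\theta C\,w\qquad\text{a.e.}
\]
If $\mathcal D$ vanishes at some time, then $w=0$ almost everywhere afterwards. In both cases
\begin{equation}\label{eq:L1}
\int_t^\infty w\diff\tau\le C\,\mathcal D(t)^\theta<\infty\qquad\text{for }t\ge\bar t.
\end{equation}

Let $\varphi$ be a test function as in Definition~\ref{def:flow}. By \eqref{eq:brakke} the non-negative function
\begin{equation}\label{eq:monphi}
t\mapsto\mu_t(\varphi)+\Lambda^{1/2}\max_K|\nabla\varphi|\int_t^\infty w\diff\tau
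\end{equation}
is non-increasing. Hence $\mu_t(\varphi)$ has a limit, which must be $\mu_\infty(\varphi)$. These test functions span a dense subspace of $C^0(K)$ and the masses are bounded, so the proof is complete.
\end{proof}

\begin{remark}\label{rem:rate}
The argument also provides a rate. By \eqref{eq:LSflow} we have $\mathcal D'\le-c\,\mathcal D^{2-2\theta}$. Squaring \eqref{eq:LSflow} and integrating over $(t-1,t)$, we get for large $t$
\[
L(t)-L_\infty\le C\,\mathcal D(t-1)^{1/(2-2\theta)}\le C\,\mathcal D(t-1)^\theta.
\]
For a test function $0\le\varphi\le1$ we use the monotonicity of \eqref{eq:monphi} for both $\varphi$ and $1-\varphi$. Together with \eqref{eq:L1} this gives
\[
|\mu_t(\varphi)-\mu_\infty(\varphi)|\le C\big(1+\max_K|\nabla\varphi|\big)\,\mathcal D(t-1)^\theta.
\]
By approximation, the supremum of $|\mu_t(\varphi)-\mu_\infty(\varphi)|$ over all $1$-Lipschitz functions $\varphi:M\to[0,1]$ is therefore
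\[
O(e^{-ct})\quad\text{if }\theta=\tfrac12,\qquad O\big(t^{-\theta/(1-2\theta)}\big)\quad\text{if }\theta\in(0,\tfrac12).
\]
The exponent $\theta$ depends only on $(M,g)$, $K$, $P$ and a bound for the initial length.
\end{remark}

\appendix

\section{Quoted results}

\begin{mythm}\label{thm:quoted}
\begin{enumerate}
\item[(i)] \emph{(\L ojasiewicz \cite{Loj}.)} If $\mathcal A$ is real analytic near $z_0\in\R^k$ and $\diff\mathcal A(z_0)=0$, then there are $C>0$ and $\theta\in(0,\frac12]$ such that $|\mathcal A(z)-\mathcal A(z_0)|^{1-\theta}\le C|\diff\mathcal A(z)|$ in a neighbourhood of $z_0$.
\item[(ii)] \emph{(Brakke \cite[5.8]{Brakke}.)} The generalized mean curvature of an integral varifold with locally bounded first variation is perpendicular to the approximate tangent space almost everywhere.
\item[(iii)] \emph{(Allard \cite[6.4]{Allard}.)} A sequence of integral varifolds in an open set, with locally uniformly bounded masses and first variations, has a subsequence that converges as varifolds to an integral varifold. In particular the first variations converge as distributions.
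\end{enumerate}
\end{mythm}

Statements (ii) and (iii) carry over from Euclidean space to Riemannian manifolds by isometric embedding.

\section{Technical proofs}\label{app:tech}

\subsection{Straight arcs and their chords}

\begin{proof}[Proof of Lemma~\ref{lem:chord}]
We work in normal coordinates at $x$ and denote the Christoffel symbols by $\Gamma$. With $E$ the parallel field along $c$ and $E_0:=E(0)$, we have
\[
c'=E+O(\eta),\qquad E'=-\Gamma(c)(c',E)=-\Gamma(c)(E,E)+O(\eta).
\]
The pair $(sE_0,E_0)$ solves this system without the error terms and has the same initial values. By Gronwall's lemma $|c(s)-sE_0|+|E(s)-E_0|\le C\eta s$. For small $\eta$, both $c'(s)$ and $\nabla r_x(c(s))=c(s)/|c(s)|$ are therefore within $C\eta$ of $E_0$, and so is $\xi=c(\ell)/|c(\ell)|$. This proves the first estimate. The second follows from
\[
\ell-r_x(c(\ell))=\int_0^\ell\big(1-\ip{c',\nabla r_x}\big)\diff s=\frac12\int_0^\ell|c'-\nabla r_x|^2\diff s.\qedhere
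\]
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{prop:neck}}

\begin{lemma}\label{lem:select}
In the setting of Proposition~\ref{prop:neck}, assume \eqref{eq:slope} and let $\delta$ be small in terms of $n$ and $Q$. Then there are $m\le Q$ locally Lipschitz maps $\omega_i$ from $(2a,b/2)$ to the unit sphere of $T_xM$, with $r|\omega_i'|\le C\delta^{1/2}$, such that $\mu\llcorner U=\sum_i[c_i]$ for $c_i(r):=\exp_x(r\omega_i(r))$.
\end{lemma}

\begin{proof}
For almost every $s\in(2a,b/2)$ let $S(s)$ be the unordered tuple of the values of $\omega$ on $\Sigma\cap\{r=s\}$, repeated according to $\vartheta$. By \eqref{eq:slope} its number of elements lies between $f_x(s)$ and $f_x(s)+C\delta$. The oscillation of $f_x$ is at most $\delta$, so this number is a constant $m\le Q$. In particular, by the coarea formula,
\begin{equation}\label{eq:shell}
\mu(\{s<r\le s'\})\le2Q(s'-s)\qquad\text{for }2a<s<s'<b/2.
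\end{equation}

For a smooth function $\phi$ on the sphere put $f^\phi(s):=\sum_{\Sigma\cap\{r=s\}}\vartheta\,\phi(\omega)|\cos\beta|$. Inserting $\psi(r)\phi(\omega)\nabla r$ into \eqref{eq:fv} gives
\begin{equation}\label{eq:fphi}
f^\phi(s')-f^\phi(s)=\int_{\{s<r\le s'\}}\!\Big(\diff(\phi\circ\omega)(T)\cos\beta+\phi(\omega)\big(\nabla^2r(T,T)+\ip{H,\nabla r}\big)\Big)\diff\mu
\end{equation}
for all $s<s'$ in a set $\mathcal R\subset(2a,b/2)$ of full measure. Using a countable $C^1$-dense family of functions, we can take $\mathcal R$ independent of $\phi$. We may also assume that, for $s\in\mathcal R$, $S(s)$ has $m$ elements and \eqref{eq:slope} holds on $\Sigma\cap\{r=s\}$.

Let $s<s'\le2s$ belong to $\mathcal R$ and set $\rho:=\delta^{1/4}(s'-s)/s$. Given $k$ elements of $S(s)$, choose $0\le\phi\le1$ equal to $1$ at these elements, equal to $0$ outside their $\rho$-neighbourhood, and with $|\diff\phi|\le2/\rho$. By \eqref{eq:hess}, \eqref{eq:omega}, \eqref{eq:slope} and \eqref{eq:shell}, the right-hand side of \eqref{eq:fphi} is at most $C\delta^{1/4}$ in absolute value. The number of elements of $S(s')$ in the $\rho$-neighbourhood is therefore at least
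\[
f^\phi(s')\ge f^\phi(s)-C\delta^{1/4}\ge k-C\delta^{1/4}>k-1.
\]
By Hall's marriage theorem there is a bijection from $S(s)$ to $S(s')$ that moves no element by more than $\rho\le2\delta^{1/4}\log(s'/s)$. Composing such bijections, we get the bound $2\delta^{1/4}\log(s'/s)$ for all $s<s'$ in $\mathcal R$.

Now take an increasing sequence of finite subsets of $\mathcal R$ with dense union. On each of them, the bijections between consecutive radii label the elements of $S$ by $m$ functions that are $2\delta^{1/4}$-Lipschitz in $\log s$. A diagonal argument and continuous extension yield maps $\omega_1,\dots,\omega_m$ on $(2a,b/2)$ with the same Lipschitz bound. They enumerate $S(s)$ on a dense subset of $\mathcal R$, and by the continuity of $S$ just shown they do so on all of $\mathcal R$.

The integral varifolds $\mu\llcorner U$ and $\sum_i[c_i]$ have the same multiplicities on almost every sphere $\{r=s\}$, and both are transversal to these spheres almost everywhere. By the coarea formula they coincide. In particular $c_i'$ is parallel to $T$ almost everywhere, and \eqref{eq:slope} together with \eqref{eq:omega} gives $r|\omega_i'|\le C\delta^{1/2}$.
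\end{proof}

\end{document}
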